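# Rigidity and proper base change for effective motivic spectra over henselian valuation rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gabber rigidity for every effective motivic spectrum over every henselian valuation ring, including mixed characteristic, with finite coefficients prime to the residue characteristic. More generally, we prove proper base change in all weights at least the relative dimension. This gives the base change conjecture of Kerz, Esnault and Wittenberg. Together with a purity theorem, also proved here, it gives the conjecture of Saito and Sato on Kato homology.

## 1. Introduction

For a quasi-compact quasi-separated scheme $X$, let $SH^{\rm eff}(X)\subset SH(X)$ be the localizing subcategory generated by the spectra $\Sigma^\infty_+Y$ with $Y$ smooth over $X$. We write $E(q)$ for the Tate twist. For an $X$-scheme $Y$, we write $\Gamma(Y,E)$ for the spectrum of sections of the pullback of $E$ to $Y$.

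**Theorem A.** *Let $V$ be a henselian valuation ring with residue field $k$, and let $m$ be an integer invertible in $V$. Let $X$ be a proper, finitely presented $V$-scheme with fibres of dimension $\le d$. For every $E\in SH^{\rm eff}(X)$ and every $q\ge d$, restriction is an equivalence*
$$\Gamma(X,E(q))/m\ \xrightarrow{\ \sim\ }\ \Gamma(X_k,E(q))/m .$$
*In particular, $\Gamma(V,E)/m\simeq\Gamma(k,E)/m$ for every $E\in SH^{\rm eff}(V)$.*

Let $H^i(-,\mathbb Z/m(q))$ be the cohomology represented by Spitzweck's motivic cohomology spectrum [Sp]. This spectrum is effective [BH, Theorem B.4], and on $X_k$ it represents cdh motivic cohomology mod $m$ [CD]. Theorem A therefore gives the following.

**Corollary B.** *For $V,X,m$ as above, all $i$ and all $q\ge d$,*
$$H^i(X,\mathbb Z/m(q))\ \cong\ H^i_{\rm cdh}(X_k,\mathbb Z/m(q)).$$

Kerz, Esnault and Wittenberg conjectured this for $q=d$, when $V$ is an excellent discrete valuation ring and $X$ is regular and projective with normal crossings special fibre ([KEW, §10]; see [Lü1, Conjecture 1.1]).

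For $X$ projective over a discrete valuation ring, Saito and Sato [SS] define $KH_a(X,\mathbb Q_\ell/\mathbb Z_\ell)$ as the homology of the Kato complex with degree $a$ term
$$\bigoplus_{\dim\overline{\{x\}}=a}H^a_{\text{ét}}\bigl(x,\mathbb Q_\ell/\mathbb Z_\ell(a-1)\bigr).$$

**Theorem C.** *Let $V$ be an excellent henselian discrete valuation ring. Let $X$ be regular, flat and projective over $V$, of pure relative dimension $d$. Let $m$ and the prime $\ell$ be invertible in $V$.*

1. *There is an isomorphism $CH_1(X)/m\cong H^{2d}_{\rm cdh}(X_k,\mathbb Z/m(d))$.*
2. *(The Saito–Sato conjecture.) Suppose that $k$ is finite and that $(X_k)_{\rm red}$ is a simple normal crossings divisor with set of components $I$. Then $KH_a(X,\mathbb Q_\ell/\mathbb Z_\ell)$ is $(\mathbb Q_\ell/\mathbb Z_\ell)^I$ for $a=1$ and zero otherwise.*

### Previous results

Rigidity for $K$-theory is due to Suslin, Gillet–Thomason and Gabber [Su, Ga1]. For general theories, the method of Suslin and Voevodsky [SV] led to rigidity for smooth henselian local schemes [AD] and to Druzhinin's theorem for smooth affine henselian pairs [Dr]. These general results require the spectrum to come from a ground field. Druzhinin points out that his method does not reach mixed characteristic [Dr, §1.6]. There, rigidity was known for special spectra, such as $K$-theory, motivic cohomology (see [Bo]), and cellular spectra on henselian local schemes essentially smooth over a Dedekind base [BØ].

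To my knowledge, the best previous results towards Corollary B and Theorem C are these.

* Saito and Sato [SS] proved Theorem C(2) for $a\le3$.
* Kerz, Esnault and Wittenberg [KEW] proved Theorem C(1) for perfect $k$ and simple normal crossings reduction, under one of five additional hypotheses. See also [BK].
* For smooth $X$, Lüders [Lü1] proved surjectivity for $(i,q)=(2d-1,d)$, and bijectivity in that bidegree when $d=2$. He also treated zero-cycles with Milnor $K$-theory coefficients [Lü2].

### Sharpness

The bound $q\ge d$ cannot be lowered. Let $X$ be the square of an elliptic curve over $\mathbb C[[t]]$ with nonconstant $j$-invariant and CM special fibre. Then $\mathrm{Pic}(X)/\ell\to \mathrm{Pic}(X_k)/\ell$ is not surjective.

The base cannot be an arbitrary regular henselian local ring. A henselian normal complex surface singularity is finite over such a ring. If its resolution contains a cycle of curves, then its $H^2_{\rm cdh}(-,\mathbb Z/\ell)$ is nonzero.

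### Method

The main step shows that, in rank one, the motivic extension by zero from the generic point can be computed as an extension by zero of Nisnevich sheaves.

Section 3 combines the relative Picard group argument of [SV] with Druzhinin's idea of choosing curves with controlled behaviour at infinity. Section 4 lifts framed correspondences to henselizations, as in [DKØ] and [Ho2]. Section 5 adapts Voevodsky's cancellation argument [Vo1] to the henselization of $\mathbb G_m$ along its special fibre. Analytic cancellation theorems were proved in other settings by Ayoub [Ay2] and Scholze [Sch]. Section 8 follows the plan of Gabber's second proof of étale absolute purity [ILO, XVI].

## 2. Conventions

We use the six operations on $SH$, with localization, proper base change and continuity ([Ay1], [Ho1, Appendix C]). Finite-dimensional quasi-compact quasi-separated schemes have finite Nisnevich homotopy dimension [CM, Theorem 3.18]. So descent spectral sequences converge, and equivalences of sheaves can be checked on stalks.

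We also use the following facts about a henselian pair $(A,I)$; see [St].

* **(H1)** For $Y$ smooth and affine over $A$, the map $Y(A)\to Y(A/I)$ is surjective. It is bijective if $Y$ is étale. Smooth algebras and étale algebras lift along any surjection of rings.
* **(H2)** Finite $A$-algebras are henselian along $I$, and henselization commutes with finite base change. If $R$ is of finite type over $A$ and $R/IR$ is finite over $A$, then $R=R^h\times R'$, with $R^h$ finite over $A$ and $IR'=R'$. This follows from Zariski's main theorem and lifting of idempotents.
* **(H3)** If rings $R\subset R'$ share an ideal $J$, the henselization of $R'$ along $J$ is $R^h\otimes_RR'$. Indeed, being henselian depends only on the ideal as a nonunital ring [Ga1].
* **(H4)** Torsion étale sheaves have the same cohomology on $\operatorname{Spec}A$ and on $\operatorname{Spec}A/I$ [Ga2].

**In Sections 3–6**, $V$ is a henselian valuation ring of rank one with perfect fraction field $K$, maximal ideal $\mathfrak m$ and residue field $k$. Fix $0\ne\pi\in\mathfrak m$, so that $K=V[1/\pi]$ and $\mathfrak m=\sqrt{(\pi)}$. Fix a prime $\ell$ invertible in $V$, and put $\Lambda=\mathbb Z/\ell$.

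Let $\mathrm{Aff}$ be the category of smooth affine $V$-schemes. A *neighbourhood* of an affine $V$-scheme $U$ is an affine étale $U'\to U$ that is an isomorphism modulo $\pi$. Put
$$U^h=\varprojlim U',\qquad U^\dagger=U^h\times_VK .$$
We extend presheaves $G$ on $\mathrm{Sm}_K$ to limits of smooth affine schemes by taking colimits, and set $G^\dagger(U)=G(U^\dagger)$.

Let $\mathrm{HI}$ be the category of $\mathbb A^1$-invariant presheaves of $\Lambda$-modules with transfers on $\mathrm{Sm}_K$. For $U,Y\in\mathrm{Aff}$, a *span* from $U$ to $Y$ is a finite locally free $U^h$-scheme $Z$ with a $V$-morphism $Z\to Y$. By (H1) and (H2) this morphism factors uniquely through $Y^h$. So spans compose, and for $Q\in\mathrm{HI}$ they act functorially on $Q^\dagger$ through their associated cycles.

We write $L$ for Nisnevich sheafification, and $\Omega G(U)$ for the fibre of $G(U\times\mathbb G_m)\to G(U\times\{1\})$.

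## 3. Henselian homotopy invariance

**Lemma 3.1.** *Let $T\in\mathrm{Aff}$. Pullback along $q:(T\times\mathbb A^1)^\dagger\to T^\dagger$ is an isomorphism on the cohomology of any bounded below complex $\mathcal K$ of étale $\Lambda$-sheaves on $T^\dagger$.*

*Proof.* Let $\mathcal M$ be the derived direct image of $\mathcal K$ on $T^h$. The map $(T\times\mathbb A^1)^h\to T^h$ is a limit of smooth affine maps. Smooth base change, (H4), homotopy invariance and (H4) again give
$$R\Gamma((T\times\mathbb A^1)^\dagger,q^*\mathcal K)=R\Gamma((T\times\mathbb A^1)^h,\mathcal M)=R\Gamma(T_k\times\mathbb A^1,\mathcal M)=R\Gamma(T_k,\mathcal M)=R\Gamma(T^h,\mathcal M).$$
The last term is $R\Gamma(T^\dagger,\mathcal K)$. ∎

**Lemma 3.2.** *Let $Y$ be affine and $y:Y\to\mathbb A^r_V$ étale. There is a morphism $z:Y\to\mathbb A^r_V$, étale along $Y_k$, such that $z_K$ is finite and flat.*

*Proof.* Choose a Noether normalization $x_1,\dots,x_r$ of $Y_K$, scaled so that $x_i\in\pi\mathcal O(Y)$. Each $y_i$ satisfies a monic equation whose coefficients are polynomials in the $x_j$, of degree at most $c$, say. Take $N>c$ and put $z_i=y_i+x_i^N$. Then $z\equiv y$ modulo $\pi$, so $z$ is étale along $Y_k$.

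Let $|\cdot|$ be a valuation, trivial on $K$, on the function field of a component of $Y_K$. Suppose that $M=\max_j|x_j|>1$, with the maximum attained at $i$. Then $|y_i|\le M^c$, so $|z_i|=M^N>1$. Hence every valuation ring containing $K[z]$ contains all the $x_j$, and $z_K$ is finite. It is flat because its source and target are smooth of pure dimension $r$. ∎

**Proposition 3.3.** *For $Q\in\mathrm{HI}$, the presheaf $Q^\dagger$ on $\mathrm{Aff}$ is $\mathbb A^1$-invariant.*

*Proof.* It suffices to show that the two restrictions $Q^\dagger(T\times\mathbb A^1)\to Q^\dagger(T)$ agree for all $T$. This follows from the next assertion, applied to the neighbourhoods $Y$ of $T\times\mathbb A^1$.

> If $Y\in\mathrm{Aff}$ and $H:(T\times\mathbb A^1)^h\to Y$ has ends $f_0,f_1:T^h\to Y$, then $f_0^*=f_1^*:Q(Y_K)\to Q(T^\dagger)$.

Embed $Y$ in some $\mathbb A^r_V$. By (H1), $Y$ is a retract of an affine étale neighbourhood of $Y$ in $\mathbb A^r_V$. So we may assume that $Y$ is étale over $\mathbb A^r_V$, and choose $z$ as in Lemma 3.2. We replace $T$ by a neighbourhood whenever convenient.

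*The curve.* Choose $a:T\times\mathbb A^1\to\mathbb A^r$ that agrees with $zH$ on $T_k\times\mathbb A^1$ and on $T^h\times\{0,1\}$. To find it, take any lift of $zH$ modulo $\mathfrak m$ and correct it by linear interpolation. Put
$$\mathcal C=Y\times_{z,\,\mathbb A^r,\,a}(T\times\mathbb A^1).$$
The map $\mathcal C\to T\times\mathbb A^1$ is étale along the special fibre, where $H$ gives it a section. By (H1) this section lifts to a map $s:(T\times\mathbb A^1)^h\to\mathcal C$ into the étale locus. By uniqueness of lifts, its ends are $s_e=(f_e,e)$ for $e=0,1$.

Put $B=T_K$. The curve $C=\mathcal C_K$ is finite and flat over $\mathbb A^1_B$. By Zariski's main theorem, it is the preimage of $\mathbb A^1_B$ in a finite $\mathbb P^1_B$-scheme $\bar C$. Let $C_\infty$ be the fibre over $\infty$, and let $\mathcal K=R(C\to B)_!\,\mu_\ell$.

*Divisibility.* Consider the group of line bundles on $\bar C$ trivialized along $C_\infty$. For every affine $B$-scheme $B'$, the Kummer sequence and proper base change give a natural injection
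$$\mathrm{Pic}(\bar C_{B'},C_{\infty,B'})/\ell\ \hookrightarrow\ H^2_{\text{ét}}(B',\mathcal K).$$
The section $s$ lies in the smooth locus, so it defines a relative Cartier divisor over $(T\times\mathbb A^1)^\dagger$. By Lemma 3.1, the two ends of its class agree in $H^2_{\text{ét}}(T^\dagger,\mathcal K)$. After replacing $T$ by a neighbourhood, we therefore have
$$\mathcal O(s_0)\cong\mathcal O(s_1)\otimes\mathcal L^{\otimes\ell}\quad\text{in }\mathrm{Pic}(\bar C,C_\infty)$$
for some $\mathcal L$ with a trivialization $\tau$ along $C_\infty$.

*The homotopy.* Let $v$ be a section of a line bundle on $\bar C$ with no zero on $C_\infty$. Its zero scheme is proper and affine over $B$, hence finite. It is also flat over $B$, since $C/B$ is flat with Cohen–Macaulay fibres of pure dimension one. So it defines a correspondence $[v]\in\mathrm{Cor}(B,Y_K)$. This construction commutes with base change, and $[vv']=[v]+[v']$. If two sections $v,v'$ of one bundle agree on $C_\infty$, then $(1-\lambda)v+\lambda v'$ gives an $\mathbb A^1$-homotopy from $[v]$ to $[v']$.

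Let $w$ be the section of the ample bundle $\mathcal O(1)$, pulled back from $\mathbb P^1$, that vanishes over $0$. By Serre vanishing, for large $n$ there is a section $v$ of $\mathcal L(n)$ that restricts to $\tau w^n$ on $C_\infty$. The sections $1_{s_0}w^{n\ell}$ and $1_{s_1}v^\ell$ then agree on $C_\infty$. Hence $f_0+n\ell[w]$ is homotopic to $f_1+\ell[v]$. Since $\ell Q=0$, we get $f_0^*=f_1^*$. ∎

## 4. Passage to the special fibre

**In this section $k$ is infinite and perfect.**

A framed correspondence from $B$ to $Y$ is an étale map $W\to\mathbb A^r_B$ together with $\psi=(\varphi,g):W\to\mathbb A^r\times Y$. Its support $Z=\varphi^{-1}(0)$ is required to be finite over $B$ and to map by a closed immersion to $\mathbb A^r_B$. The data are taken up to refining $W$ around $Z$. The support is locally free over $B$, and $W$ can be taken affine if $B$ is affine [EHKSY, §2.1 and Appendix A].

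Let $\mathbb ZF_*(k)$ be the linear category of framed correspondences of [GP]. Call a presheaf of $\Lambda$-modules on $\mathbb ZF_*(k)$ *admissible* if it is additive, $\mathbb A^1$-invariant and quasi-stable. The last condition means that the suspension correspondences act invertibly. Admissible presheaves form an abelian category. For admissible $P$, Garkusha and Panin prove the following ([GP, Theorem 1.1 and its proof]; see also [EHKSY, §3.4]).

* **(F1)** If $P$ vanishes on function fields, then $P_{\rm Nis}=0$.
* **(F2)** The presheaves $H^i_{\rm Nis}(-,P_{\rm Nis})$ are admissible.
* **(F3)** $P(W)=P_{\rm Nis}(W)$ for $W$ open in the affine line over a function field.

Their extra hypothesis in characteristic $2$ holds, because $\ell$ is then odd.

For a function field $\kappa$, the group $H^1(\mathbb G_{m,\kappa},P_{\rm Nis})$ is a quotient of $H^1(\mathbb A^1_\kappa,P_{\rm Nis})=0$. Apply (F1) to $H^i(-\times\mathbb G_m,P_{\rm Nis})$ for $i>0$, and to the kernel and cokernel of $P(-\times\mathbb G_m)\to P_{\rm Nis}(-\times\mathbb G_m)$. For $Y$ henselian local and essentially smooth, this gives
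$$R\Gamma_{\rm Nis}(Y\times\mathbb G_m,P_{\rm Nis})=P(Y\times\mathbb G_m).\tag{1}$$

**Lemma 4.1.** *For $Q\in\mathrm{HI}$ there is an admissible $\bar Q$ with $\bar Q(U_k)=Q^\dagger(U)$, naturally in $U\in\mathrm{Aff}$.*

*Proof.* Let $U,Y\in\mathrm{Aff}$. Let $W\to\mathbb A^r_{U^h}$ be affine and étale, and let $\psi=(\varphi,g):W\to\mathbb A^r\times Y$ reduce to a framed correspondence over $k$. By (H2), $\varphi^{-1}(0)=Z\sqcup Z'$ with $Z$ finite over $U^h$ and $Z'_k=\emptyset$. By Nakayama's lemma, $Z\to\mathbb A^r_{U^h}$ is a closed immersion. Removing $Z'$ thus gives a framed correspondence $[W,\psi]$ from $U^h$ to $Y$. This construction commutes with base change in $U$.

Every framed correspondence from $U_k$ to $Y_k$ lifts in this way. By (H1) we can lift the étale scheme, and then lift the morphism on a neighbourhood. The support of a lift is a span, so it defines a map $Q^\dagger(Y)\to Q^\dagger(U)$.

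This map does not depend on the lift. The supports of two lifts are henselian and have the same special fibre. So an étale neighbourhood of that special fibre is an étale neighbourhood of both supports. We can therefore write the lifts as $[W,\psi_0]$ and $[W,\psi_1]$, with $\psi_0\equiv\psi_1$ modulo $\mathfrak m$. These maps glue to a morphism on the closed subscheme
$$(W\times\{0,1\})\cup(W_k\times\mathbb A^1)\subset W\times\mathbb A^1 .$$
By (H1) it extends to an affine étale neighbourhood of this subscheme. The construction above yields a framed correspondence from $(U\times\mathbb A^1)^h$ to $Y$ whose ends are the two lifts. They act equally by Proposition 3.3.

Lifts can be composed, because a framed correspondence from $U^h$ to $Y$ factors uniquely through every neighbourhood of $Y$. The action is additive in disjoint supports, and suspensions act as the identity. Every smooth affine $k$-scheme lifts to $V$. We thus obtain $\bar Q$ on the affine objects of $\mathbb ZF_*(k)$, and it is $\mathbb A^1$-invariant by Proposition 3.3.

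For a general smooth separated $Y$, put $\bar Q(Y)=\mathrm{Hom}(\mathbb ZF_*(-,Y)|_{\rm affines},\bar Q)$. Let $J\to Y$ be a vector bundle torsor with $J$ affine (Jouanolou–Thomason). Framed correspondences from affine schemes to $Y$ lift to $J$, so $\bar Q(Y)\to\bar Q(J)$ is injective. Hence suspensions act as the identity on $\bar Q(Y)$, and the two restrictions $\bar Q(Y\times\mathbb A^1)\to\bar Q(Y)$ agree. ∎

**Proposition 4.2.** *Let $G$ be a complex of presheaves with transfers on $\mathrm{Sm}_K$ whose homology presheaves lie in $\mathrm{HI}$.*

1. *$LG^\dagger$ is $\mathbb A^1$-invariant.*
2. *$L\Omega G^\dagger\to\Omega LG^\dagger$ is an equivalence.*
3. *If $G$ is acyclic on function fields, then $LG^\dagger=0$.*

*Proof.* Put $Q_a=H_aG$. Direct image along a closed immersion is exact for the Nisnevich topology. Lemma 4.1 therefore puts the descent spectral sequence in the form
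$$H^i_{\rm Nis}(U_k,(\bar Q_a)_{\rm Nis})\ \Rightarrow\ H_{a-i}(LG^\dagger(U)).$$
Now (F2) gives the first assertion. Formula (1) gives the second on stalks.

For the third, let $\xi$ be a generic point of $U_k$. Then $\bar Q_a(\xi)=Q_a(\mathcal O^h_{U,\xi}[1/\pi])$. In étale coordinates, this ring is ind-étale over $V[x]_{\mathfrak mV[x]}[1/\pi]=K(x)$. It is thus a filtered colimit of finite products of function fields. So $\bar Q_a(\xi)=0$, and (F1) applies. ∎

## 5. Cancellation on the henselian circle

For $X\in\mathrm{Sm}_K$, let $C(X)=\mathrm{Cor}_K(-\times\Delta^\bullet,X)\otimes\Lambda$ be the Suslin complex. Let $e:\mathbb G_m\to\mathbb G_m$ be the constant map $1$, and put $\epsilon=\mathrm{id}-e$. We call the summand cut out by this projector *reduced*. Tensoring with $\epsilon$ and restricting along $(U\times\mathbb G_m)^\dagger\to U^\dagger\times\mathbb G_m$ defines
$$\sigma:C(X)^\dagger\longrightarrow\Omega\bigl(C(X_+\wedge\mathbb G_m)^\dagger\bigr).$$

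**Proposition 5.1.** *The map $\sigma$ is a quasi-isomorphism on every $U\in\mathrm{Aff}$.*

Put $c(U,X)=\mathrm{Cor}_K(U^\dagger,X)\otimes\Lambda$ and $D(U,X)=c(U\times\Delta^\bullet,X)$.

**Lemma 5.2.** *The complexes $C(X)^\dagger(U)$ and $D(U,X)$ are naturally quasi-isomorphic, compatibly with $\sigma$.*

*Proof.* Both map to the double complex $\mathrm{Cor}_K((U\times\Delta^a)^\dagger\times\Delta^b,X)\otimes\Lambda$. By Proposition 3.3, its homology in the $b$-direction is constant in $a$. So the map from $C(X)^\dagger(U)$ is a quasi-isomorphism.

For fixed $b$, the map $\mathrm{Cor}(-,X)\to\mathrm{Cor}(-\times\Delta^b,X)$ is an $\mathbb A^1$-homotopy equivalence of presheaves. It remains one after applying $\dagger$, because homotopies restrict along $(U\times\mathbb A^1)^\dagger\to U^\dagger\times\mathbb A^1$. It therefore induces a quasi-isomorphism in the $a$-direction [MVW, Lecture 2]. So the map from $D(U,X)$ is a quasi-isomorphism too. ∎

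**Lemma 5.3.** *For $Q\in\mathrm{HI}$, exchanging the factors acts by $-1$ on the part of $Q^\dagger(U\times\mathbb G_m^2)$ that is reduced in both variables.*

*Proof.* We follow [Vo1]. Let $a,b$ be units on $T\in\mathrm{Aff}$. The divisor
$$\lambda(y-a)(y-b)+(1-\lambda)(y-ab)(y-1)=0$$
in $T\times\mathbb A^1\times\mathbb G_m$ is finite and locally free over $T\times\mathbb A^1$, so it gives a span. Proposition 3.3 then shows that $\zeta(a)+\zeta(b)=\zeta(ab)+\zeta(1)$ for all $\zeta\in Q^\dagger(T\times\mathbb G_m)$.

Hence a class $\xi$ that is reduced in both variables is bimultiplicative. Taking $\zeta(y)=\xi(y,y)$ also gives $\xi(ab,ab)=\xi(a,a)+\xi(b,b)$. So $\xi(a,b)+\xi(b,a)=0$. Now take $a,b$ to be the two coordinates. ∎

The next two lemmas are the key point. A cycle over the circle $|t|=1$ extends to a thin annulus. On that annulus, the equation $t^n=u$ has no solutions near the boundary once $n$ is large.

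For $N\ge1$ put
$$\mathbb T_N=\operatorname{Spec}V[\pi t^j:0<|j|\le N].$$
This is a flat model of $\mathbb G_{m,K}$, and it receives a map from $\mathbb G_{m,V}$.

**Lemma 5.4.** *$(U\times\mathbb G_m)^\dagger=\varprojlim_N(U\times\mathbb T_N)^\dagger$.*

*Proof.* Let $A=\mathcal O(U)$ and $J=\pi A[t^{\pm1}]$. The union of the rings $\mathcal O(U\times\mathbb T_N)$ is $R=A+J$. Since $J^2\subset\pi R\subset J$, the henselizations of $R$ along $\pi$ and along $J$ agree. By (H3), $A[t^{\pm1}]^h=R^h\otimes_RA[t^{\pm1}]$. Inverting $\pi$ gives $R^h[1/\pi]$. Finally, henselization commutes with filtered colimits. ∎

Let $Z\in c(U\times\mathbb T_N,X\times\mathbb G_m)$, and let $u$ be the coordinate on the target $\mathbb G_m$. The cycle $Z$ is defined over $\mathcal C_K$ for some neighbourhood $\mathcal C$ of $U^h\times\mathbb T_N$. It is supported on a closed subscheme $\Sigma\subset\mathcal C_K\times X\times\mathbb G_m$ that is finite and finitely presented over $\mathcal C_K$. Put
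$$\Sigma_n=\Sigma\cap\{t^n=u\},\qquad \Sigma_n^+=\Sigma_n\times_{\mathcal C}\mathcal C^h .$$

**Lemma 5.5.** *For large $n$, the scheme $\Sigma_n^+$ is open and closed in $\Sigma_n$ and finite over $U^\dagger$. Its formation commutes with base change along morphisms $U_1\to U$ in $\mathrm{Aff}$.*

*Proof.* Choose $c$ such that $\pi^cu$ and $\pi^cu^{-1}$ are integral over $\mathcal O(\mathcal C)$ on $\Sigma$. Let $n>cN$. Let $R$ be the image of $\mathcal O(\mathcal C)$ in $\mathcal O(\Sigma_n)$, and let $R_1=R[\pi^cu,\pi^cu^{-1}]$. Then $R_1$ is a finite extension of $R$. For $0<|j|\le N$ we have
$$(\pi t^j)^n=\pi^{\,n-c|j|}\,(\pi^cu^{\pm1})^{|j|}\in\pi R_1 .$$
By lying over, each $\pi t^j$ is nilpotent in $R/\pi R$. These elements generate $R/\pi R$ over $\mathcal O(U^h)$, so $R/\pi R$ is finite over $\mathcal O(U^h)$.

By (H2), $R=R^h\times R'$, where $R^h$ is finite over $\mathcal O(U^h)$ and $\pi$ is invertible in $R'$. Both properties persist after base change to $U_1^h$. The scheme $\Sigma_n$ is finite over $\operatorname{Spec}R[1/\pi]$, and $\Sigma_n^+$ is its part over $R^h$. All the claims follow. ∎

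Descend these data to a neighbourhood $U'$ of $U$, so that we are working with smooth $K$-varieties. Along $\Sigma_n^+$ the divisor $\{t^n=u\}$ meets $Z$ properly. Take the part of the intersection cycle supported on $\Sigma_n^+$ and push it forward to $U'_K\times X$. Its components are finite over $U'_K$ and have the same dimension as $U'_K$. We obtain
$$\mathrm{tr}_n(Z)\in c(U,X).$$
By [Fu, Theorems 6.2 and 6.4], its fibre at a geometric point $\beta$ of $U^\dagger$ is
$$\mathrm{tr}_n(Z)_\beta=\sum_{w\in(\Sigma_n^+)_\beta}i\bigl(w;\,Z_\beta\cdot\{t^n=u\}\bigr)\,[\mathrm{pr}_X(w)].\tag{2}$$

An element of $c(U,X)$ is determined by its geometric fibres. So, for large $n$, $\mathrm{tr}_n(Z)$ is independent of $\mathcal C$ and $\Sigma$. Formula (2) and Lemma 5.5 also give the following identities. Each holds once $n$ is large in terms of the cycles involved.

* **(T1)** $\mathrm{tr}_n$ is additive and commutes with pullback along $U_1\to U$.
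* **(T2)** $\mathrm{tr}_n(\epsilon\otimes Z)=\epsilon\otimes\mathrm{tr}_n(Z)$, where $\epsilon$ acts on an additional $\mathbb G_m$ in the source and the target.
* **(T3)** $\mathrm{tr}_n(Z_0\otimes\epsilon)=-Z_0$ for $Z_0\in c(U,X)$.

For (T3), the cycles $Z_0\otimes\mathrm{id}$ and $Z_0\otimes e$ lead to the equations $t^{n-1}=1$ and $t^n=1$. With $\mathcal C=U^h\times\mathbb T_N$, the ring $R$ is then finite over $\mathcal O(U^h)$, so $\Sigma_n^+=\Sigma_n$. The two traces are $(n-1)Z_0$ and $nZ_0$.

*Proof of Proposition 5.1.* By Lemma 5.2 we may work with the complexes $D$. By Lemma 5.4, finitely many chains and identities over $\mathbb G_m$ are defined over a single $\mathbb T_N$. We can then apply $\mathrm{tr}_n$ to all of them, with a single large $n$. By (T1), it commutes with the differential $\partial$.

If $\sigma Z=\partial H$, then $-Z=\partial\,\mathrm{tr}_nH$ by (T3). So $\sigma$ is injective on homology.

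Let $W$ be a cycle of the complex $D(U\times\mathbb G_m,X\times\mathbb G_m)$, reduced in the source and the target. The cycles $W\otimes\epsilon$ and $\epsilon\otimes W$ differ by exchanging two copies of $\mathbb G_m$ in the source and two in the target. Each exchange acts by $-1$ on homology: the first by Lemma 5.3, the second by its classical version [Vo1, §4]. Hence
$$W\otimes\epsilon-\epsilon\otimes W=\partial H$$
for some $H$. Apply $\mathrm{tr}_n$ in the last variables. By (T2) and (T3),
$$-W-\sigma(\mathrm{tr}_nW)=\partial\,\mathrm{tr}_nH .$$
Since $\mathrm{tr}_nW$ is a cycle, projecting to the reduced summand shows that $\sigma$ is surjective on homology. ∎

## 6. Rigidity in rank one

Let $j:\operatorname{Spec}K\to\operatorname{Spec}V$ be the open immersion. For $F\in SH(K)$ put $\Theta(F)=\Gamma(V,j_!F)$. The functor $\Theta$ preserves colimits.

**Theorem 6.1.** *Suppose that $K$ has finite transcendence degree over its prime field. Then $\Theta(F)/\ell=0$ for all $F\in SH^{\rm eff}(K)$.*

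*Proof.* In Steps 2 and 3 we assume that $k$ is infinite and perfect. Step 4 removes this assumption.

**Step 1: a criterion.** View $F\in SH(K)$ as a sequence of $\mathbb A^1$-invariant sheaves of spectra $F_b$, $b\ge0$, with equivalences $F_b\simeq\Omega F_{b+1}$. Put $\Psi_b(F)=LF_b^\dagger$. As in Section 5, there are bonding maps $\Psi_b(F)\to\Omega\Psi_{b+1}(F)$. Call $F$ *good* if all $\Psi_b(F)$ are $\mathbb A^1$-invariant and all bonding maps are equivalences. The functors $F\mapsto\Psi_b(F)(U)$ preserve colimits, so the good objects form a localizing subcategory.

We claim that $\Theta(F)=0$ for good $F$. The $\Psi_b(F)$ form an object $\Psi\in SH(V)$ with $j^*\Psi=0$. Restriction from $U_K$ to $U^\dagger$ gives a map $j_*F\to\Psi$. Its fibre $N$ satisfies $j^*N=F$.

At a point $x\in U_k$, both $(j_*F)_b$ and $\Psi_b$ have stalk $F_b(\mathcal O^h_{U,x}[1/\pi])$. So $N_b$ has zero stalks on all special fibres. It is therefore the extension by zero of $F_b$ as a Nisnevich sheaf, and hence a colimit of shifts of sheaves represented by smooth $K$-schemes. Since $N=\varinjlim_b\mathbb G_m^{\wedge-b}\wedge\Sigma^\infty_{\mathbb G_m}N_b$, the object $N$ lies in the image of $j_!$. Thus $N=j_!F$. Finally, $\Theta(F)=N_0(V)$ is the stalk at the closed point, which is zero.

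**Step 2: motives are good.** Let $F=H\Lambda\wedge\Sigma^\infty_+X$ with $X\in\mathrm{Sm}_K$. By [HKØ, Theorem 5.8], $F$ is the spectrum underlying the motive of $X$. Put $C_b=C(X_+\wedge\mathbb G_m^{\wedge b})$. Voevodsky's theorems over the perfect field $K$ [MVW, Vo1] give $F_b=LC_b$. The homology presheaves of $F_b$ lie in $\mathrm{HI}$, and the bonding maps are given by tensoring with $\epsilon$.

Proposition 4.2(3), applied to the cone of $C_b\to F_b$, gives $\Psi_b(F)=LC_b^\dagger$. This is $\mathbb A^1$-invariant by Proposition 4.2(1). The bonding maps are equivalences by Propositions 5.1 and 4.2(2). So $F$ is good.

It follows that $H\Lambda\wedge G$ is good for every effective $G$. Each slice $s_qG$ with $q\ge0$ is an effective module over $s_0\mathbb 1=H\mathbb Z$ [Le, GRSØ]. Its bar resolution then shows that $s_q(G)/\ell$ is good.

**Step 3: slice convergence.** Let $\rho=[-1]:\mathbb 1\to\mathbb G_m$, with cofibre $\mathbb 1/\rho$. Put $F'=F\wedge\mathbb 1/\rho\wedge\mathbb 1/\ell$. We use the following result of Bachmann, Elmanto and Østvær [BEØ, Theorem 5.3].

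> Let $K$ have finite virtual $\ell$-cohomological dimension, with $\ell\ne\operatorname{char}K$. Let $G\in SH(K)$ be bounded below in the homotopy $t$-structure and killed by powers of $\ell$ and of $\rho$. Then each tower of homotopy sheaves $\{\underline\pi_{a,b}f_qG\}_q$ of the effective covers is pro-zero on smooth schemes of bounded dimension.

This applies to $G=F'$ with $F=\Sigma^\infty_+X$. By the descent spectral sequence, the towers of presheaves $\{\pi_a(f_qF')_b\}_q$ are also pro-zero on smooth schemes of bounded dimension. Apply $\dagger$, and then the descent spectral sequence on $U$. We find that $\{\pi_a\Psi_b(f_qF')(U)\}_q$ is pro-zero for all $a$, $b$ and $U$.

Let $\delta(G)$ be the fibre of $\Psi_b(G)(U)\to\Psi_b(G)(U\times\mathbb A^1)$, or of $\Psi_b(G)(U)\to\Omega\Psi_{b+1}(G)(U)$. The tower $\{\pi_a\delta(f_qF')\}_{q\ge0}$ is pro-zero. By Step 2 its transition maps are isomorphisms. So it vanishes, and $F'=f_0F'$ is good. Passing to colimits gives $\Theta(F')=0$ for all effective $F$.

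**Step 4: arbitrary residue fields.** There is a filtered union $V_\infty=\bigcup V_i$ with infinite perfect residue field, where each $V_i$ is a henselian valuation ring, finite free over $V$ of degree prime to $\ell$. If $k$ is finite, use unramified extensions. If $k$ is imperfect of characteristic $p$, adjoin $p$-power roots of lifts of a $p$-basis.

Let $g:\operatorname{Spec}K_i\to\operatorname{Spec}K$ be the map of generic points. It is finite étale. Since $V_i$ is finite over $V$, the pullback $\Theta_V(F')\to\Theta_{V_i}(g^*F')$ is $\Theta_V$ applied to the unit $F'\to g_*g^*F'$. The composite of this unit with the trace is multiplication by an element of $GW(K)$ of rank $[K_i:K]$ [Ho1].

That element acts invertibly on $F'$. Indeed, its rank is prime to $\ell$, and the elements $\langle a\rangle-1=\eta[a]$ act nilpotently because $[a]^2=[a]\rho$. By continuity, $\pi_*\Theta_V(F')$ injects into the corresponding groups for $V_\infty$. These vanish by Step 3.

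**Step 5: inverting $\rho$.** Applying the above to all $\mathbb G_m^{\wedge b}\wedge F$ gives
$$\Theta(F)/\ell\simeq\Theta(F[\rho^{-1}])/\ell .$$
By [Ba], $SH(K)[\rho^{-1}]$ is the category of sheaves of spectra on the profinite space of orderings of $K$. It is therefore generated by its unit.

If $\operatorname{char}k=p>0$, then $1-4p$ is a square in $K$ by Hensel's lemma. So $K$ has no orderings and the category is zero.

If $\operatorname{char}k=0$, then by localization we must show that $\Gamma(V,\mathbb 1[\rho^{-1}])\simeq\Gamma(k,\mathbb 1[\rho^{-1}])$. By local uniformization, $V$ is a filtered colimit, along local maps, of henselian local rings of smooth $\mathbb Q$-schemes. For these rings, $\rho$-periodic spectra are rigid [Ba, Corollary 44]. Continuity finishes the proof. ∎

## 7. Proof of Theorem A

We may assume that $m=\ell$ is prime. Both sides preserve colimits in $E$, so we may take $E=\Sigma^\infty_+Y$ with $Y$ smooth and finitely presented over $X$.

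The ring $V$ is the filtered colimit of the henselizations of the rings $V\cap K_0$, where $K_0$ runs over the finitely generated subfields of $K=\operatorname{Frac}V$. The schemes $X$ and $Y$, properness, and the bound on fibre dimension all descend to one of these rings. By continuity we may thus assume that $K$ has finite transcendence degree over its prime field. Then $V$ has finite rank, and all its residue fields have finite transcendence degree.

Let $f:X\to\operatorname{Spec}V$ be the structure map, and put $G=f_*E(q)/\ell$. Its formation commutes with base change. We prove $\Gamma(V,G)\simeq\Gamma(k,G)$ by induction on the rank. Rank zero is trivial.

*Rank one.* If $K$ has characteristic $p>0$, replace $V$ by its perfection. This is harmless, because universal homeomorphisms induce equivalences on $SH[1/p]$ [EK]. So we may assume that $K$ is perfect.

By localization, the fibre of the restriction map is $\Theta(F)/\ell$, where $F=(f_K)_!(E(q)|_{X_K})$. Stratify $X_K$ by smooth equidimensional subschemes $W$ with trivial tangent bundle, and let $w:W\to\operatorname{Spec}K$ be their structure maps. Then $F$ is a finite extension of the objects
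$$w_!\bigl(E(q)|_W\bigr)=w_\sharp(E|_W)(q-\dim W)[-2\dim W].$$
These are effective because $q\ge d\ge\dim W$. Theorem 6.1 applies.

*Higher rank.* Choose a prime $\mathfrak p$ that is neither zero nor maximal. Then $V_{\mathfrak p}$ and $V/\mathfrak p$ are henselian valuation rings of smaller rank. Milnor excision for motivic spectra [EHIK] gives
$$\Gamma(V,G)\simeq\Gamma(V_{\mathfrak p},G)\times_{\Gamma(\kappa(\mathfrak p),G)}\Gamma(V/\mathfrak p,G).$$
Using the induction hypothesis twice, we get $\Gamma(V,G)\simeq\Gamma(V/\mathfrak p,G)\simeq\Gamma(k,G)$. ∎

## 8. Purity

From now on $V$ is an excellent henselian discrete valuation ring with uniformizer $\pi$, and $S=\operatorname{Spec}V$.

**Theorem 8.1.** *Let $Z\to X$ be a closed immersion of codimension $c$ between regular quasi-projective $S$-schemes, and let $m$ be invertible in $V$. Then the Gysin maps*
$$H^{i-2c}(Z,\mathbb Z/m(q-c))\to H^i_Z(X,\mathbb Z/m(q))$$
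*are isomorphisms.*

Two cases are known: regular schemes over a field [Dé], and the closed point of a discrete valuation ring [Sp]. We use the fundamental classes of [DJK], with their composition, projection and excess intersection formulas.

*Proof.* We may take $m=\ell$ and work with modules over the spectrum $\Lambda_X=(H\mathbb Z/\ell)_X$. For regular quasi-projective $f:X\to S$ of virtual relative dimension $d$, let $P_X$ be the cone of the fundamental class
$$\theta_X:\Lambda_X\to f^!\Lambda_S(-d)[-2d].$$
It suffices to prove that $P_X=0$ for all such $X$. Composition of fundamental classes and the two known cases give the following.

* **(a)** $P_{X'}=g^*P_X$ for smooth $g:X'\to X$.
* **(b)** $P_X=0$ if $X$ lies over $K$ or over $k$.
* **(c)** For a regular closed subscheme $i:Z\to X$ lying over $k$, the object $i^!P_X$ is a shift of the cone of the Gysin map.
* **(d)** $P_X$ vanishes at the generic points of $X_k$.

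**Step 1: blow-ups.** Suppose that $P_X=0$. Let $i:Z\to X$ be regular of codimension two, lying over $k$, with trivial normal bundle. Let $b:\tilde X\to X$ be its blow-up, with exceptional divisor $e:E=\mathbb P^1_Z\to\tilde X$. We claim that $b_*P_{\tilde X}=0$.

Suppress degrees and weights. We have $H(E)=H(Z)\oplus\xi H(Z)$, where $\xi=c_1(\mathcal O(1))$. Descent for the blow-up square gives a long exact sequence
$$\cdots\to H_Z(X)\xrightarrow{b^*}H_E(\tilde X)\xrightarrow{e^*}H(E)/H(Z)\to\cdots .$$
For $z\in H(Z)$, the excess intersection formula gives $e_*(\xi z)=b^*i_*z$ and $e^*e_*z=-\xi z$. Since $i_*:H(Z)\to H_Z(X)$ is bijective, so is $e_*:H(E)\to H_E(\tilde X)$. The same holds after any smooth base change on $X$. As $P_{\tilde X}$ is supported on $E$, the claim follows from (c).

**Step 2: monomial models.** For $0\ne a\in\mathbb N^r$ put
$$X_a=\operatorname{Spec}V[x_1,\dots,x_r,u^{\pm1}]/(ux_1^{a_1}\cdots x_r^{a_r}-\pi).$$
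We show that $P_{X_a}=0$ by induction, first on the number $\nu$ of nonzero entries of $a$ and then on $\sum a_i$.

If $\nu=1$, we may take $r=1$ by (a). The group $\mathbb G_m$ acts by $\lambda(x_1,u)=(\lambda x_1,\lambda^{-a_1}u)$. For any point $y$ of the special fibre, the action sends the generic point of $\mathbb G_m\times y$ to the generic point of the special fibre. By (a) and (d), the pullback of $P_{X_a}$ to $\kappa(y)(\lambda)$ vanishes. So does its pullback to $\kappa(y)$, since every dense open subset of $\mathbb A^1$ has a zero-cycle of degree one. Pullbacks to points are jointly conservative [BH, Proposition B.3], so $P_{X_a}=0$.

If $\nu\ge2$, arrange that $a_1\ge a_2>0$, and put $a'=(a_1-a_2,a_2,\dots,a_r)$. By induction, $P_{X_{a'}}=0$. Let $\tilde X$ be the blow-up of $X_{a'}$ along $Z=\{x_1=x_2=0\}$. The chart $x_2=x_1x_2'$ is $X_a$. Where $x_2'$ is invertible, its power can be absorbed into $u$, which lowers $\nu$. So $P_{\tilde X}$ is supported on the two disjoint sections $0$ and $\infty$ of $\mathbb P^1_Z$. Each section maps to $X_{a'}$ by a closed immersion. Hence $b_*P_{\tilde X}=0$ forces $P_{\tilde X}=0$.

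**Step 3: alterations.** Let $X$ be connected and flat, with nonempty special fibre. Gabber's theorem [ILO, X, Theorems 2.4 and 3.5] provides a finite extension of traits $S'\to S$ and a projective alteration $h:X'\to X$ of degree prime to $\ell$, with the following properties. The scheme $X'$ is regular and log smooth over $S'$, and its reduced special fibre has simple normal crossings. Explicitly, $X'$ is étale locally smooth over
$$\{w_1^{b_1}\cdots w_s^{b_s}\,y_1^{a_1}\cdots y_r^{a_r}=\pi'\},$$
where the $w_i$ are invertible and some exponent is invertible in $V$. By (b) and (d), $P_{S'}=0$. So we may compute $P_{X'}$ over $S'$.

Zariski locally on $X'$, write $\pi'=v\prod y_i^{a_i}$, where $v$ is a unit and the $y_i$ define the components of the special fibre. Define $X'\times\mathbb G_m^r\to X_a$ by $x_i=\lambda_iy_i$ and $u=v\prod\lambda_i^{-a_i}$. This map is smooth. Indeed, the question is étale local and independent of the choice of the $y_i$. In the displayed model, the map is a base change of the smooth character $(w,\lambda)\mapsto w^b\lambda^{-a}$. Now (a) and Step 2 give $P_{X'}=0$.

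For any module $M$ on $X$, the composite $M\to h_*h^*M\to h_*h^!M\to M$ is multiplication by $h_*(1)\in H^0(X,\Lambda(0))$. The étale realization of this class is locally constant, and its generic value is $\deg h$. So the class is invertible at every point, hence invertible. Apply this composite to the source and target of $\theta_X$. It exhibits $\theta_X$ as a retract of $h_*\theta_{X'}$. Hence $P_X=0$. ∎

## 9. Proof of Theorem C

Let $A$ be $\mathbb Z/m$ or $\mathbb Q_\ell/\mathbb Z_\ell$. By Theorem 8.1, the coniveau spectral sequence of $X$ has the form
$$E_1^{c,q}=\bigoplus_{\operatorname{codim}x=c}H^{q-c}(x,A(d-c))\ \Rightarrow\ H^{c+q}(X,A(d)).$$
It maps to the étale coniveau spectral sequence, which has the same form by Gabber's purity theorem [ILO, XVI]. By the norm residue theorem [Vo2], the map on $E_1^{c,q}$ is bijective for $q\le d$. The motivic terms vanish for $q>d$.

It follows that $H^{2d}(X,\mathbb Z/m(d))=E_2^{d,d}$. This group is $CH_1(X)/m$, since the relevant differential is the divisor map up to sign [SS, §1]. Corollary B now gives assertion 1.

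For assertion 2, take $A=\mathbb Q_\ell/\mathbb Z_\ell$, and put
$$\Phi(Y)=\operatorname{cone}\bigl(R\Gamma(Y,A(d))\to R\Gamma_{\text{ét}}(Y,A(d))\bigr).$$
The coniveau spectral sequence of $\Phi(X)$ consists of the étale rows $q\ge d+1$. If $\dim\overline{\{x\}}=a$, then $H^i_{\text{ét}}(x,A(a-1))=0$ for $i>a$ [SS, §2]. So only the row $q=d+1$ remains, and it is the Kato complex. Thus
$$KH_a(X,A)=H^{2d+2-a}\Phi(X).$$

Corollary B and étale proper base change give $\Phi(X)\simeq\Phi(X_k)$. We compute the right side by descent for the closed cover of $(X_k)_{\rm red}$ by its components.

Let $Y$ be a smooth $k$-variety of dimension less than $d$. A point of codimension $c$ has $\ell$-cohomological dimension at most $d-c$. So $\Phi(Y)=0$. This applies to all intersections of two or more components.

Let $Y$ be a component. Then $H^{2d+1-a}\Phi(Y)$ is the degree $a$ homology of Kato's original complex for the smooth projective variety $Y$ over the finite field $k$. By the theorem of Kerz and Saito [KS], this homology is $A$ for $a=0$ and zero otherwise.

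Therefore $\Phi(X)\simeq A^I[-2d-1]$, which is assertion 2. ∎
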